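\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{problem}{Gerstenhaber Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\renewcommand{\L}{\mathbb{L}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\diag}{diag}
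\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title[Three commuting matrices]{The sharp bound for the algebra generated by three commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $\dim_\F\F[A_1,A_2,A_3]\leq n$ for any three pairwise commuting $n\times n$ matrices over any field $\F$. This solves the Gerstenhaber problem and shows that Bergman's constant $r_3$ equals $1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a field $\F$. We study the dimension of the unital algebra $\F[A_1,\ldots,A_m]$ generated by pairwise commuting matrices $A_1,\ldots,A_m\in\M_n(\F)$, and we determine its largest possible value when $m=3$.

\subsection*{Gerstenhaber problem}
The inequality $\dim_\F\F[A_1,\ldots,A_m]\leq n$ follows from the Cayley--Hamilton theorem when $m=1$. For $m=2$ it goes back to Motzkin--Taussky \cite{MT} and Gerstenhaber \cite{Ger}. It is false for $m=4$, since the matrix units $E_{13},E_{14},E_{23},E_{24}$ generate a five-dimensional commutative subalgebra of $\M_4(\F)$. The remaining case has been open since 1961.

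\begin{problem}
Do three pairwise commuting $n\times n$ matrices always generate an algebra of dimension at most $n$?
\end{problem}

The classical proof for pairs uses the irreducibility of the commuting variety. In characteristic zero it also works for triples with $n\leq 10$ \cite{Siv}, but the variety of commuting triples is reducible for large $n$ \cite{Gur,HOm}. Further special cases were settled by Rajchgot and Satriano \cite{RS} and by Cherny, Satriano and Song \cite{CSS}. An account of the problem is given in \cite{HO}.

\subsection*{Bergman question}
Let $c_m(\F)$ be the supremum of $\frac1n\dim_\F\F[A_1,\ldots,A_m]$ over all $n\geq1$ and all commuting $m$-tuples in $\M_n(\F)$, and put $r_m=\sup_\F c_m(\F)$. Bergman \cite[\S6]{Ber} asked whether $r_m$ is finite. Li, Luo, Song and Zeng \cite{LLSZ} showed that it is, by proving
\begin{equation*}
\dim_\F\F[A_1,\ldots,A_m]\leq(2^m-1)(n-1)+1.
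\end{equation*}
For $m\geq3$ and $n\geq2$, Luo, Song and Zeng \cite{LSZ} improved this to
\begin{equation}\label{eq: LSZ}
\dim_\F\F[A_1,\ldots,A_m]\leq\lceil C_m(n-1)\rceil,\qquad C_m=\frac{\Gamma(m)}{\Gamma\left(\frac{m+1}{2}\right)^2}.
\end{equation}
For three matrices these bounds are $7n-6$ and $2n-2$, and the latter is the best earlier general bound known to us. The coefficient $C_m$ is optimal for the rank invariant on which the proof of \eqref{eq: LSZ} is based \cite[Theorem 1.3]{LSZ}, so a smaller coefficient requires another method.

\subsection*{Sharp bound}
We show that the Gerstenhaber problem has a positive answer. The symbol $\ell_D$ denotes length over a commutative ring $D$.

\begin{theorem}\label{thm: main}
The following statements hold.
\begin{enumerate}[(i)]
\item Let $\F$ be any field, and let $A_1,A_2,A_3\in\M_n(\F)$ commute pairwise. Then
\begin{equation*}
\dim_\F\F[A_1,A_2,A_3]\leq n.
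\end{equation*}
Consequently, $c_3(\F)=r_3=1$.
\item Let $M$ be a module of finite length over a Dedekind domain $D$, and let $D[Y,Z]\subset\End_D(M)$ be the subalgebra generated by two commuting endomorphisms. Then $\ell_D(D[Y,Z])\leq\ell_D(M)$.
\item Let $(R,\m)$ be a commutative Artinian local ring with residue characteristic $p$, and let $\m$ be generated by three elements. Assume that $R$ contains a field, or that $p\notin\m^2$, or that $\m$ is generated by two elements. Then $\ell_R(R)\leq\ell_R(M)$ for every faithful $R$-module $M$.
\end{enumerate}
\end{theorem}

For one endomorphism over a principal ideal domain, part (ii) is Wadsworth's generalization \cite{Wad} of the theorem on commuting pairs. Bergman \cite[\S5]{Ber} suggested that the conclusion of (iii) should hold whenever $\m$ has two generators, and possibly whenever it has three. Part (iii) proves the first statement in full, and the second except when $0\neq p\in\m^2$.

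\begin{remark}
For $m\geq4$, the examples in \cite[\S3]{LLSZ} give $c_m(\F)\geq\binom{m-2}{\lfloor(m-2)/2\rfloor}$. By Theorem \ref{thm: main}(i), this binomial coefficient is the exact value at $m=3$. The theorem also gives $\dim_\F\F[A_1,\ldots,A_4]\leq2n$ whenever $A_4$ satisfies a monic quadratic equation over $\F[A_1,A_2,A_3]$. The quadruples in \cite[\S3]{LLSZ} are of this kind, so $2$ is the optimal coefficient for this class. We do not determine $r_m$ for $m\geq4$, and we do not improve \eqref{eq: LSZ} in that range.
\end{remark}

\medskip
\noindent\textbf{\underline{Sketch of Proof of (i)}}
\medskip

As in \cite{Wad}, we absorb $A_1$ into the ring of scalars. After localization, we have a module $M$ of finite length over a discrete valuation ring $D$, together with two commuting endomorphisms $Y,Z$. Let $\K$ be the fraction field of $D$. For a lattice $L$ in the product ring $\K^N$, write $\nu(L)$ for the valuation of its determinant and $L^\vee$ for its dual.

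The main ingredient is the inequality
\begin{equation*}
\nu(L_1L_2)+\nu(\OO)\geq\nu(L_1)+\nu(L_2)
\end{equation*}
for lattices $L_1,L_2$ that are modules over an order $\OO=D[y,z]\subset\K^N$ with two generators. It amounts to the integrality of certain rational functions on a variety whose points consist of two commuting pairs with the same joint spectrum. Integrality can be tested in codimension one. A dimension count shows that in codimension one at least one of the two pairs has a cyclic vector, and in that case the inequality is an equality.

The other ingredient is the Hilbert--Burch theorem. After an extension of $D$, it allows us to write $M=\OO^\vee/L$ for such an order. The annihilator of $M$ in $\OO$ is then $(\OO^\vee L^\vee)^\vee$, and hence
\begin{equation*}
\ell_D(D[Y,Z])=-\nu(\OO^\vee L^\vee)-\nu(\OO)\leq\nu(L)-\nu(\OO^\vee)=\ell_D(M).
\end{equation*}
The triple is never deformed, so the reducibility of the variety of commuting triples causes no difficulty.

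\section{Proof of Theorem \ref{thm: main}(i)}

\subsection{Dimension count ingredient}

For nilpotent matrices, the estimate in (ii) below is the familiar count of commuting pairs by Jordan type; compare Baranovsky \cite{Bar} and Premet \cite{Pre}. We include a proof that is valid in every characteristic.

\begin{lemma}\label{lem: count}
Let $k\subset\L$ be fields, and let $Y,Z\in\M_N(\L)$ be commuting matrices whose characteristic polynomials are products of linear factors in $k[t]$. Let $b$ be the total number of Jordan blocks of $Y$, and let $r$ be the number of distinct joint eigenvalues of $(Y,Z)$. Then
\begin{enumerate}[(i)]
\item $b\geq r$, and if $b=r$, then $\L^N$ is a cyclic $\L[Y,Z]$-module.
\item the field $k(Y,Z)$ generated over $k$ by the entries of $Y$ and $Z$ satisfies
\begin{equation*}
\trdeg_k k(Y,Z)\leq N^2-b.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
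(i) Let $\L^N=V_1\oplus\cdots\oplus V_r$ be the decomposition into joint generalized eigenspaces. Each $V_i$ contributes at least one Jordan block of $Y$, so $b\geq r$. If $b=r$, then $V_i=\L[Y]v_i$ for some $v_i$. The projection onto $V_i$ is the product of a spectral projection of $Y$ and one of $Z$, so it belongs to $\L[Y,Z]$. Hence $v_1+\cdots+v_r$ generates $\L^N$.

(ii) We may replace $\L$ by an algebraic closure, and $k$ by its algebraic closure in that field. Let $J\in\M_N(k)$ be the Jordan form of $Y$, let $\mathcal C\subset\M_N(k)$ be the centralizer of $J$, and put $c=\dim_k\mathcal C$. For a matrix $W$, write $\det(tI-W)=t^N+\sum_{j=1}^N\sigma_j(W)t^{N-j}$. Since $\sigma_j(Z)\in k$, the set
\begin{equation*}
T=\{W\in\mathcal C:\ \sigma_j(W)=\sigma_j(Z)\text{ for }1\leq j\leq N\}
\end{equation*}
is a closed algebraic subset of $\mathcal C$.

We claim that $\dim T\leq c-b$. Embed $\mathcal C$ in $\PP(\mathcal C\oplus k)\cong\PP^c$ by $W\mapsto[W:1]$. Every point $[W:u]$ of the closure $\overline T$ satisfies the homogeneous equations $\sigma_j(W)=\sigma_j(Z)u^j$. In particular, $W$ is nilpotent if $u=0$. Let $\mathcal S\subset\mathcal C$ be the $b$-dimensional space of diagonal matrices that are scalar on each Jordan block of $J$. It contains no nonzero nilpotent matrix. Thus the $(b-1)$-dimensional linear space $\PP(\mathcal S\oplus0)$ is disjoint from $\overline T$. The projective dimension theorem \cite[Theorem I.7.2]{Har} gives $\dim T+b-1<c$, which is the claim.

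Now consider the morphism
\begin{equation*}
\mu:\GL_N\times T\to\M_N\times\M_N,\qquad(g,W)\mapsto(gJg^{-1},gWg^{-1}),
\end{equation*}
and let $\Sigma$ be the closure of its image. The unit group $\mathcal C^\times$ is connected of dimension $c$. It acts freely on $\GL_N\times T$ by $h\cdot(g,W)=(gh^{-1},hWh^{-1})$. This action preserves every irreducible component, and $\mu$ is constant on its orbits. By the theorem on fiber dimensions,
\begin{equation*}
\dim\Sigma\leq N^2+\dim T-c\leq N^2-b.
\end{equation*}
Finally, choose $g\in\GL_N(\L)$ with $Y=gJg^{-1}$. Then $g^{-1}Zg$ is an $\L$-point of $T$, so $(Y,Z)$ is an $\L$-point of $\Sigma$. Hence $\trdeg_kk(Y,Z)\leq\dim\Sigma$.
\end{proof}

\subsection{Lattice inequality ingredient}

Let $D$ be a discrete valuation ring with fraction field $\K$, uniformizer $\pi$ and valuation $\nu$, normalized by $\nu(\pi)=1$. We regard $\K^N$ as a ring under coordinatewise multiplication. The pairing $\langle u,v\rangle=\sum_iu_iv_i$ satisfies $\langle uv,w\rangle=\langle u,vw\rangle$.

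A \emph{lattice} is a finitely generated $D$-submodule $L\subset\K^N$ that spans $\K^N$ over $\K$. Equivalently, $L=GD^N$ for some $G\in\GL_N(\K)$. We put
\begin{equation*}
\nu(L)=\nu(\det G),\qquad L^\vee=\{u\in\K^N:\ \langle u,L\rangle\subset D\}.
\end{equation*}
The product $L_1L_2$ of two lattices is the $D$-span of all $uv$ with $u\in L_1$ and $v\in L_2$. It is again a lattice.

\begin{lemma}\label{lem: lattice}
Let $L$ be a lattice. Then
\begin{enumerate}[(i)]
\item $\ell_D(L/L')=\nu(L')-\nu(L)$ for every lattice $L'\subset L$.
\item $\nu(L)$ is the minimum of $\nu(\det(v_1,\ldots,v_N))$, where $v_1,\ldots,v_N$ run through any given set of generators of $L$.
\item $L^\vee$ is a lattice, $\nu(L^\vee)=-\nu(L)$, and $L^{\vee\vee}=L$.
\item $\nu(vL)=\nu(L)+\sum_i\nu(v_i)$ for every $v=(v_i)\in(\K^\times)^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Smith normal form. In (ii), each determinant has valuation at least $\nu(L)$, and the generating set contains a basis by Nakayama's lemma. If $L=GD^N$, then $L^\vee=(G^{\mathsf T})^{-1}D^N$ and $vL=\diag(v)GD^N$. This gives (iii) and (iv).
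\end{proof}

Consider now the following data over $D$.
\begin{itemize}
\item[$(*)$] Vectors $y,z\in D^N$ such that the $N$ pairs $(y_i,z_i)$ are distinct, and matrices $G,H\in\GL_N(\K)$ such that the four matrices
\begin{equation}\label{eq: four}
\begin{aligned}
Y_1&=G^{-1}\diag(y)G,&\qquad Z_1&=G^{-1}\diag(z)G,\\
Y_2&=H^{-1}\diag(y)H,& Z_2&=H^{-1}\diag(z)H
\end{aligned}
\end{equation}
have entries in $D$.
\end{itemize}
Put $\OO=D[y,z]\subset D^N$, $L_1=GD^N$ and $L_2=HD^N$. Since the pairs $(y_i,z_i)$ are distinct, $\K[y,z]=\K^N$, so $\OO$ is a lattice. The condition on the matrices \eqref{eq: four} says exactly that $L_1$ and $L_2$ are $\OO$-submodules of $\K^N$.

Let $\tau$ denote a choice of $N$ monomials $f_1,\ldots,f_N$ in two variables and of $N$ pairs $(p_j,q_j)\in\{1,\ldots,N\}^2$. Define
\begin{equation}\label{eq: Phi}
\Phi_\tau=\frac{\det\bigl(f_j(y_i,z_i)\bigr)_{i,j}\cdot\det\bigl(G_{ip_j}H_{iq_j}\bigr)_{i,j}}{\det G\cdot\det H}.
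\end{equation}

\begin{lemma}\label{lem: defect}
For any data $(*)$,
\begin{enumerate}[(i)]
\item $\min_\tau\nu(\Phi_\tau)=\nu(\OO)+\nu(L_1L_2)-\nu(L_1)-\nu(L_2)$.
\item if $L_1$ or $L_2$ is a cyclic $\OO$-module, then $\Phi_\tau\in D$ for all $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The monomials in $y,z$ generate $\OO$ as a $D$-module. The coordinatewise products of a column of $G$ with a column of $H$ generate $L_1L_2$. Apply Lemma \ref{lem: lattice}(ii) to these two generating sets.

(ii) By symmetry, assume $L_1=\OO v$. All coordinates of $v$ are nonzero because $L_1$ spans $\K^N$, and $L_1L_2=vL_2$. By Lemma \ref{lem: lattice}(iv),
\begin{equation*}
\nu(L_1L_2)-\nu(L_2)=\sum_i\nu(v_i)=\nu(L_1)-\nu(\OO).
\end{equation*}
So the minimum in (i) is $0$.
\end{proof}

To remove the cyclicity assumption we pass to universal data. The first determinant in \eqref{eq: Phi} is one of the alternants in Haiman's work on the Hilbert scheme of the plane \cite{Hai}, where statements are also often reduced to the complement of a locus of codimension two. We use no result from that theory.

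In the next lemma, $y_i,z_i,G_{ij},H_{ij}$ $(1\leq i,j\leq N)$ are independent indeterminates, and
\begin{equation*}
U=\Z[y_i,z_i,G_{ij},H_{ij}]\bigl[(\det G\cdot\det H)^{-1}\bigr].
\end{equation*}
Formulas \eqref{eq: four} and \eqref{eq: Phi} define matrices $Y_1,Z_1,Y_2,Z_2\in\M_N(U)$ and elements $\Phi_\tau\in U$. Let $B\subset U$ be the subring generated by the $y_i$, the $z_i$ and the entries of these four matrices, and let $\E$ be the fraction field of $B$. Finally, put $G'=(G_{ij}/G_{i1})_{i,j}$ and $H'=(H_{ij}/H_{i1})_{i,j}$.

\begin{lemma}\label{lem: universal}
With this notation,
\begin{enumerate}[(i)]
\item replacing $(G,H)$ by $(G',H')$ changes neither the matrices \eqref{eq: four} nor the elements $\Phi_\tau$.
\item $G',H'\in\GL_N(\E)$, every $\Phi_\tau$ lies in $\E$, and $\trdeg_\Q\E=2N^2$.
\item every $\Phi_\tau$ is integral over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
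(i) The matrices $G'$ and $H'$ arise from $G$ and $H$ by left multiplication with invertible diagonal matrices. Such a factor commutes with $\diag(y)$ and $\diag(z)$. It multiplies both the numerator and the denominator of \eqref{eq: Phi} by its determinant.

(ii) We have $G'Y_1=\diag(y)G'$, and the eigenvalues $y_i$ of $Y_1$ are distinct. Hence, over the fraction field of $U$, the $i$-th row of $G'$ is the unique solution $w$ of the linear system $wY_1=y_iw$, $w_1=1$. The coefficients of this system lie in $\E$, so the entries of $G'$ do too. The same argument with $Y_2$ applies to $H'$. By (i), it follows that $\Phi_\tau\in\E$ and
\begin{equation*}
\E=\Q\bigl(y_i,\ z_i,\ G_{ij}/G_{i1},\ H_{ij}/H_{i1}\ :\ 1\leq i\leq N,\ 2\leq j\leq N\bigr).
\end{equation*}
These $2N+2N(N-1)=2N^2$ generators are algebraically independent.

(iii) Let $\widetilde B$ be the integral closure of $B$ in $\E$. Since $B$ is a domain of finite type over $\Z$, the ring $\widetilde B$ is a finite $B$-module \cite[7.8.3]{EGA}. Thus $\widetilde B$ is a Noetherian normal domain. Its localizations at the primes of height one are therefore discrete valuation rings, and their intersection is $\widetilde B$ \cite[Theorems 11.2 and 11.5]{Mat}. Fix a prime $\q$ of height one and put $D_\q=\widetilde B_\q$. It suffices to show that $\Phi_\tau\in D_\q$.

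Let $\L$ be the residue field of $D_\q$, let $k_0$ be the prime field of $\L$, and denote residues by a bar. The dimension formula for domains of finite type over the universally catenary ring $\Z$ \cite[Theorem 15.6]{Mat} gives
\begin{equation}\label{eq: lower}
\trdeg_{k_0}\L=\trdeg_\Q\E+\mathrm{ht}(\q\cap\Z)-\mathrm{ht}(\q)\geq2N^2-1.
\end{equation}

Let $r$ be the number of distinct pairs among the $(\bar y_i,\bar z_i)$, and let $k\subset\L$ be the field generated by their coordinates. Then $\trdeg_{k_0}k\leq2r$. For $s=1,2$, the matrices $Y_s,Z_s$ commute, and
\begin{equation*}
\det(tI-\alpha Y_s-\beta Z_s)=\prod_{i=1}^N(t-\alpha y_i-\beta z_i)\qquad\text{in }B[t,\alpha,\beta].
\end{equation*}
Reducing this identity, we see that the characteristic polynomials of $\overline Y_s$ and $\overline Z_s$ split over $k$. After triangularizing $\overline Y_s$ and $\overline Z_s$ simultaneously and comparing linear factors, we also see that their joint eigenvalues are the pairs $(\bar y_i,\bar z_i)$. So Lemma \ref{lem: count} applies to both reduced pairs, with the same $k$ and the same $r$.

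Let $b_s$ be the number of Jordan blocks of $\overline Y_s$. Since $\widetilde B$ is integral over $B$, the field $\L$ is algebraic over $k(\overline Y_1,\overline Z_1,\overline Y_2,\overline Z_2)$. By Lemma \ref{lem: count}(ii),
\begin{equation}\label{eq: upper}
\trdeg_{k_0}\L\leq2r+(N^2-b_1)+(N^2-b_2).
\end{equation}
Formulas \eqref{eq: lower} and \eqref{eq: upper} give
\begin{equation*}
(b_1-r)+(b_2-r)\leq1.
\end{equation*}
Both summands are nonnegative integers by Lemma \ref{lem: count}(i), so one of them is zero. By symmetry, assume $b_1=r$. Then $\L^N$ is a cyclic $\L[\overline Y_1,\overline Z_1]$-module. Lift a generator to $w\in D_\q^N$. Nakayama's lemma gives $D_\q^N=D_\q[Y_1,Z_1]w$, and multiplying by $G'$ we obtain
\begin{equation*}
G'D_\q^N=D_\q[y,z]\cdot(G'w).
\end{equation*}
By (i) and (ii), the tuple $(y,z,G',H')$ satisfies $(*)$ over the discrete valuation ring $D_\q$, whose fraction field is $\E$. We have just shown that its first lattice is cyclic. Hence $\Phi_\tau\in D_\q$ by Lemma \ref{lem: defect}(ii).
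\end{proof}

We return to an arbitrary discrete valuation ring $D$.

\begin{proposition}\label{prop: inequality}
Let $y,z\in D^N$ be such that the pairs $(y_i,z_i)$ are distinct, and put $\OO=D[y,z]$. If the lattices $L_1,L_2\subset\K^N$ are $\OO$-submodules, then
\begin{equation*}
\nu(L_1L_2)+\nu(\OO)\geq\nu(L_1)+\nu(L_2).
\end{equation*}
\end{proposition}

\begin{proof}
Write $L_1=GD^N$ and $L_2=HD^N$. Then $(y,z,G,H)$ satisfies $(*)$. Evaluation at this tuple is a ring homomorphism $U\to\K$ that maps $B$ into $D$. By Lemma \ref{lem: universal}(iii), the value of each $\Phi_\tau$ is integral over $D$, and so it lies in $D$. The inequality follows from Lemma \ref{lem: defect}(i).
\end{proof}

\subsection{Hilbert--Burch ingredient}

We use the following part of the Hilbert--Burch theorem \cite[Theorem 20.15]{Eis}. Let $\Psi$ be an $a\times(a+1)$ matrix over a Noetherian commutative ring $P$. If the ideal $\mathfrak a$ generated by its $a\times a$ minors contains a regular sequence of length two, then
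\begin{equation}\label{eq: HB}
0\longrightarrow P^a\xrightarrow{\ \Psi^{\mathsf T}\ }P^{a+1}\longrightarrow P\longrightarrow P/\mathfrak a\longrightarrow0
\end{equation}
is exact, where the map $P^{a+1}\to P$ is given by the signed minors.

Let $a\geq1$. For an $a\times(a+1)$ matrix $C$ over a commutative ring $\Lambda$, define a matrix over the polynomial ring $\Lambda[x_1,x_2]$ by
\begin{equation*}
\Psi_C=x_1\,(I_a\mid0)+x_2\,(0\mid I_a)-C.
\end{equation*}
Let $\OO_C$ be the quotient of $\Lambda[x_1,x_2]$ by the $a\times a$ minors of $\Psi_C$. The formation of $\OO_C$ commutes with any change of the ring $\Lambda$. Part (iii) below is an instance of the classical method of smoothing a scheme of codimension two by perturbing its Hilbert--Burch matrix (see \cite{Sch}).

\begin{lemma}\label{lem: HB}
Let $P=D[x_1,x_2]$.
\begin{enumerate}[(i)]
\item Over any ring $\Lambda$, the $\binom{a+1}2$ monomials of degree less than $a$ generate $\OO_C$ as a $\Lambda$-module.
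\item If $\Lambda=D$, then $\OO_C$ is a free $D$-module, and there is an isomorphism of $P$-modules
\begin{equation*}
\Coker(\Psi_C:P^{a+1}\to P^a)\cong\Hom_D(\OO_C,D).
\end{equation*}
\item There is a nonzero polynomial $\Delta$ over $\K$ in $a(a+1)$ variables with the following property. If $\Lambda=\K$ and $\Delta(C)\neq0$, then $\OO_C$ is \'etale, that is, a finite product of finite separable field extensions of $\K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the rows of $\Psi_C$ by $1,\ldots,a$ and the columns by $0,\ldots,a$.

(i) The minor obtained by deleting column $j$ is $x_1^jx_2^{a-j}$ plus terms of degree less than $a$. Hence, in $\OO_C$, every monomial of degree at least $a$ is a linear combination of monomials of smaller degree.

(ii) By (i) and the Cayley--Hamilton theorem, the ideal of minors contains a nonconstant monic polynomial in $x_1$ and one in $x_2$. These two polynomials form a regular sequence, so \eqref{eq: HB} is a free resolution of $\OO_C$ over $P$. Its terms are also free over $D$. The same argument over $D/\pi D$ shows that the resolution stays exact modulo $\pi$. Thus $\Tor_1^D(\OO_C,D/\pi D)=0$, and the finitely generated $D$-module $\OO_C$ is free. Dualizing \eqref{eq: HB} gives
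\begin{equation*}
\Ext_P^2(\OO_C,P)\cong\Coker\Psi_C.
\end{equation*}

We compute the same module in a second way. Let $X_1,X_2\in\End_D(\OO_C)$ be the multiplications by $x_1,x_2$. The Koszul complex of the two commuting endomorphisms $x_i\otimes1-1\otimes X_i$ of $P\otimes_D\OO_C$ is a free resolution of $\OO_C$ over $P$. Indeed, it is obtained by applying $-\otimes_P\OO_C$ to the Koszul resolution of $P$ over $P\otimes_DP$, and that resolution splits over the second factor. Put $\omega=\Hom_D(\OO_C,D)$. Dualizing the Koszul complex gives
\begin{equation*}
\Ext^2_P(\OO_C,P)\cong(P\otimes_D\omega)\Big/\sum_{i=1}^2(x_i\otimes1-1\otimes X_i^{\mathsf T})(P\otimes_D\omega)\cong\omega.
\end{equation*}

(iii) The field $\K$ is infinite, so we can choose distinct $\lambda_1,\ldots,\lambda_a\in\K$. Let $C_0$ be the matrix for which row $i$ of $\Psi_{C_0}$ has $x_1-\lambda_i$ in column $i-1$, has $x_2-\lambda_i$ in column $i$, and is zero elsewhere. The minors of $\Psi_{C_0}$ are
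\begin{equation*}
\prod_{i\leq j}(x_1-\lambda_i)\prod_{i>j}(x_2-\lambda_i)\qquad(0\leq j\leq a).
\end{equation*}
They all vanish at the $\binom{a+1}2$ distinct points $(\lambda_p,\lambda_q)$ with $p\leq q$. Evaluation at these points maps $\OO_{C_0}$ onto a product of $\binom{a+1}2$ copies of $\K$, and this map is an isomorphism by (i).

Now let $\mathbf C$ be a matrix of indeterminates, and put $\Lambda=\K[\mathbf C]$. By (i), the module $\Omega$ of K\"ahler differentials of $\OO_{\mathbf C}$ over $\Lambda$ is finitely generated over $\Lambda$. Its fiber at a matrix $C$ over $\K$ is the module of differentials of $\OO_C$ over $\K$, which vanishes if and only if $\OO_C$ is \'etale. The fiber at $C_0$ is zero. By Nakayama's lemma, there is $\Delta\in\Lambda$ with $\Delta\Omega=0$ and $\Delta(C_0)\neq0$. This $\Delta$ has the required property.
\end{proof}

We shall split the \'etale algebra by enlarging $D$. The next lemma shows that this is harmless.

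\begin{lemma}\label{lem: extension}
Let $\K'/\K$ be a finite separable extension. Then there are a discrete valuation ring $D'\supset D$ with fraction field $\K'$ and an integer $e\geq1$ such that, for every $D$-module $M$ of finite length,
\begin{enumerate}[(i)]
\item $\ell_{D'}(D'\otimes_DM)=e\,\ell_D(M)$.
\item the map $D'\otimes_DR\to\End_{D'}(D'\otimes_DM)$ is injective for every $D$-subalgebra $R\subset\End_D(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D'$ be the localization of the integral closure of $D$ in $\K'$ at a maximal ideal, and put $e=\ell_{D'}(D'/\pi D')$. The $D$-module $D'$ is torsion-free, hence flat. Tensoring a composition series of $M$ with $D'$ gives (i). Flatness also gives an injection $D'\otimes_DR\to D'\otimes_D\End_D(M)$. Since $M$ is finitely presented, the target is $\End_{D'}(D'\otimes_DM)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}(i)}

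\begin{proposition}\label{prop: DVR}
Let $M$ be a module of finite length over a discrete valuation ring $D$, let $Y,Z\in\End_D(M)$ commute, and put $R=D[Y,Z]\subset\End_D(M)$. Then $\ell_D(R)\leq\ell_D(M)$.
\end{proposition}

\begin{proof}
Assume $M\neq0$, and choose $h$ with $\pi^hM=0$. Let $P=D[x_1,x_2]$ act on $M$ through $x_1\mapsto Y$ and $x_2\mapsto Z$. Choose a surjection $\varepsilon:D^a\to M$ and matrices $\widetilde Y,\widetilde Z\in\M_a(D)$ with $\varepsilon\widetilde Y=Y\varepsilon$ and $\varepsilon\widetilde Z=Z\varepsilon$. These lifts need not commute. Extend $\varepsilon$ to a $P$-linear surjection $P^a\to M$. Its kernel contains $\pi^hP^a$ and the columns of $x_1I_a-\widetilde Y$ and $x_2I_a-\widetilde Z$.

Let $\Delta$ be as in Lemma \ref{lem: HB}(iii). Since $D$ is infinite, there is an $a\times(a+1)$ matrix $C'$ over $D$ such that
\begin{equation*}
C=(\widetilde Y\mid0)+(0\mid\widetilde Z)+\pi^hC'
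\end{equation*}
satisfies $\Delta(C)\neq0$. Every column of
\begin{equation*}
\Psi_C=(x_1I_a-\widetilde Y\mid0)+(0\mid x_2I_a-\widetilde Z)-\pi^hC'
\end{equation*}
lies in the kernel of $P^a\to M$. Let $\OO=\OO_C$, formed over $D$. By Lemma \ref{lem: HB}, the $D$-module $\OO$ is free of finite rank $N$, the algebra $\K\otimes_D\OO$ is \'etale, and there is a surjection of $P$-modules
\begin{equation}\label{eq: surjection}
\Hom_D(\OO,D)\cong\Coker\Psi_C\longrightarrow M.
\end{equation}
In particular, $N\geq1$.

Choose a finite separable extension $\K'/\K$ that splits $\K\otimes_D\OO$, and let $D'$ and $e$ be as in Lemma \ref{lem: extension}. Passing from $D$ to $D'$ multiplies both $\ell_D(R)$ and $\ell_D(M)$ by $e$, and it preserves the surjection \eqref{eq: surjection}. We may therefore assume that $\K\otimes_D\OO=\K^N$ as $\K$-algebras.

Let $y,z\in\K^N$ be the images of $x_1,x_2$, so that $\OO=D[y,z]$. Their coordinates are integral over $D$ and hence lie in $D$. The pairs $(y_i,z_i)$ are distinct because $\K[y,z]=\K^N$. The pairing on $\K^N$ identifies the $\OO$-module $\Hom_D(\OO,D)$ with $\OO^\vee$. Thus \eqref{eq: surjection} gives
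\begin{equation*}
M\cong\OO^\vee/L
\end{equation*}
for an $\OO$-submodule $L\subset\OO^\vee$. It is a lattice, since it contains $\pi^h\OO^\vee$. Consequently,
\begin{equation*}
R\cong\OO/Q,\qquad\text{where }Q=\{f\in\OO:\ f\OO^\vee\subset L\}.
\end{equation*}

We claim that
\begin{equation}\label{eq: annihilator}
Q=(\OO^\vee L^\vee)^\vee.
\end{equation}
Since $L=L^{\vee\vee}$, an element $f\in\K^N$ satisfies $f\OO^\vee\subset L$ if and only if $\langle f,uv\rangle=\langle fu,v\rangle$ lies in $D$ for all $u\in\OO^\vee$ and $v\in L^\vee$. Hence $Q=\OO\cap(\OO^\vee L^\vee)^\vee$. On the other hand, $L\subset\OO^\vee$ implies $1\in\OO\subset L^\vee$. So $\OO^\vee\subset\OO^\vee L^\vee$, and dualizing gives $(\OO^\vee L^\vee)^\vee\subset\OO$. This proves \eqref{eq: annihilator}.

The identity $\langle fu,v\rangle=\langle u,fv\rangle$ shows that the lattices $\OO^\vee$ and $L^\vee$ are $\OO$-submodules. By Formula \eqref{eq: annihilator}, Lemma \ref{lem: lattice} and Proposition \ref{prop: inequality},
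\begin{equation*}
\begin{aligned}
\ell_D(R)&=\nu(Q)-\nu(\OO)\\
&=-\nu(\OO^\vee L^\vee)-\nu(\OO)\\
&\leq-\nu(\OO^\vee)-\nu(L^\vee)\\
&=\nu(L)-\nu(\OO^\vee)=\ell_D(M),
\end{aligned}
\end{equation*}
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}(i)]
Regard $V=\F^n$ as an $\F[x]$-module with $x$ acting as $A_1$. Then $R=\F[A_1,A_2,A_3]$ is the $\F[x]$-subalgebra of $\End_{\F[x]}(V)$ generated by $A_2$ and $A_3$. Let $\p$ be a maximal ideal of $\F[x]$, and write $\ell_\p$ for length over the discrete valuation ring $\F[x]_\p$. Localization is exact and commutes with $\End$ for finitely presented modules. Hence $R_\p$ is the subalgebra of $\End_{\F[x]_\p}(V_\p)$ generated by $A_2$ and $A_3$. By Proposition \ref{prop: DVR},
\begin{equation*}
\dim_\F R=\sum_\p\dim_\F(\F[x]/\p)\,\ell_\p(R_\p)\leq\sum_\p\dim_\F(\F[x]/\p)\,\ell_\p(V_\p)=n.
\end{equation*}
Equality holds when $A_1$ is a single Jordan block and $A_2=A_3=0$. Hence $c_3(\F)=r_3=1$.
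\end{proof}

\section{Proof of Theorem \ref{thm: main}(ii) and (iii)}

\subsection{Proof of Theorem \ref{thm: main}(ii)}

\begin{proof}[Proof of Theorem \ref{thm: main}(ii)]
If $D$ is a field, the assertion is a special case of (i). Otherwise $D_\p$ is a discrete valuation ring for every maximal ideal $\p$. Put $R=D[Y,Z]$. As in the preceding proof, $R_\p$ is the subalgebra of $\End_{D_\p}(M_\p)$ generated by $Y$ and $Z$. Proposition \ref{prop: DVR} gives
\begin{equation*}
\ell_D(R)=\sum_\p\ell_{D_\p}(R_\p)\leq\sum_\p\ell_{D_\p}(M_\p)=\ell_D(M).\qedhere
\end{equation*}
\end{proof}

\begin{remark}
Proposition \ref{prop: inequality} also has a global form. Let $\OO=\Z[\alpha,\beta]$ be an order in a number field, and let $\mathfrak a,\mathfrak b$ be nonzero ideals of $\OO$. Then
\begin{equation}\label{eq: norm}
[\OO:\mathfrak a\mathfrak b]\geq[\OO:\mathfrak a]\,[\OO:\mathfrak b].
\end{equation}
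To see this, fix a prime $p$, and apply Lemma \ref{lem: extension} with $D=\Z_{(p)}$ and with $\K'$ a Galois closure of the number field. After tensoring $\OO,\mathfrak a,\mathfrak b$ with $D'$, Proposition \ref{prop: inequality} and Lemma \ref{lem: lattice}(i) show that the exponent of $p$ on the left of \eqref{eq: norm} is at least the exponent on the right.

Inequality \eqref{eq: norm} was studied by Marseglia \cite{Mar}, who proved it under a different hypothesis, namely that every ideal of the ring is generated by three elements. He also showed that it fails for the quartic order $\Z+p\Z[\alpha]$, which has three generators as a ring. So Proposition \ref{prop: inequality} does not extend to orders with three generators, in agreement with the failure of the bound $n$ for four matrices.
\end{remark}

\subsection{Proof of Theorem \ref{thm: main}(iii)}

We combine Proposition \ref{prop: DVR} with Cohen's structure theory, as Bergman \cite[\S5]{Ber} did with Wadsworth's theorem.

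\begin{proof}[Proof of Theorem \ref{thm: main}(iii)]
We may assume that $M$ has finite length. We first find a discrete valuation ring $D$ with uniformizer $\pi$ and a local homomorphism $D\to R$ such that the residue fields agree and $\m=\pi R+yR+zR$ for some $y,z\in\m$.

If $R$ contains a field, then it has a coefficient field $k$ \cite[Theorem 28.3]{Mat}. Take $D=k[[\pi]]$, send $\pi$ to one of three generators of $\m$, and let $y,z$ be the other two.

If $R$ contains no field, then $p>0$. By \cite[Theorems 29.1 and 29.2]{Mat}, there are a discrete valuation ring $D$ with uniformizer $\pi=p$ and a local homomorphism $D\to R$ that induces an isomorphism of residue fields. By assumption, either $p\notin\m^2$ or $\m$ has two generators. In both cases $\m/(\m^2+pR)$ has dimension at most two over $R/\m$, and Nakayama's lemma provides $y$ and $z$.

Since the residue fields agree, each $\m^j/\m^{j+1}$ is generated over $D$ by the monomials of degree $j$ in $\pi,y,z$. As $\m$ is nilpotent, $y$ and $z$ generate $R$ as a $D$-algebra. Moreover, every $R$-module has the same length over $R$ as over $D$. Because $M$ is faithful, $R$ is identified with the subalgebra of $\End_D(M)$ generated by the actions of $y$ and $z$. Proposition \ref{prop: DVR} now gives $\ell_R(R)\leq\ell_R(M)$.
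\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar}
V.~Baranovsky, \emph{The variety of pairs of commuting nilpotent matrices is irreducible}, Transform. Groups \textbf{6} (2001), 3--8.

\bibitem{Ber}
G.~M. Bergman, \emph{Commuting matrices, and modules over Artinian local rings}, preprint (2013), arXiv:1309.0053.

\bibitem{CSS}
R.~Cherny, M.~Satriano and Y.~Song, \emph{On the algebra generated by three commuting matrices: combinatorial cases}, Electron. J. Combin. \textbf{31} (2024), no.~4, Paper 4.43.

\bibitem{Eis}
D.~Eisenbud, \emph{Commutative Algebra with a View Toward Algebraic Geometry}, Graduate Texts in Mathematics 150, Springer, 1995.

\bibitem{Ger}
M.~Gerstenhaber, \emph{On dominance and varieties of commuting matrices}, Ann. of Math. (2) \textbf{73} (1961), 324--348.

\bibitem{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{24} (1965).

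\bibitem{Gur}
R.~M. Guralnick, \emph{A note on commuting pairs of matrices}, Linear and Multilinear Algebra \textbf{31} (1992), 71--75.

\bibitem{Hai}
M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001), 941--1006.

\bibitem{Har}
R.~Hartshorne, \emph{Algebraic Geometry}, Graduate Texts in Mathematics 52, Springer, 1977.

\bibitem{HO}
J.~Holbrook and K.~C. O'Meara, \emph{Some thoughts on Gerstenhaber's theorem}, Linear Algebra Appl. \textbf{466} (2015), 267--295.

\bibitem{HOm}
J.~Holbrook and M.~Omladi\v{c}, \emph{Approximating commuting operators}, Linear Algebra Appl. \textbf{327} (2001), 131--149.

\bibitem{LLSZ}
J.~Li, C.~Luo, X.~Song and Y.~Zeng, \emph{Linear bounds and sharp exponential growth for commuting matrix algebra}, preprint (2026), arXiv:2611.08135.

\bibitem{LSZ}
C.~Luo, X.~Song and Y.~Zeng, \emph{Linear bound for commuting matrix algebra II}, preprint (2026), arXiv:2611.11550.

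\bibitem{Mar}
S.~Marseglia, \emph{Super-multiplicativity of ideal norms in number fields}, arXiv:1810.02238.

\bibitem{Mat}
H.~Matsumura, \emph{Commutative Ring Theory}, Cambridge Studies in Advanced Mathematics 8, Cambridge University Press, 1986.

\bibitem{MT}
T.~S. Motzkin and O.~Taussky, \emph{Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. \textbf{80} (1955), 387--401.

\bibitem{Pre}
A.~Premet, \emph{Nilpotent commuting varieties of reductive Lie algebras}, Invent. Math. \textbf{154} (2003), 653--683.

\bibitem{RS}
J.~Rajchgot and M.~Satriano, \emph{New classes of examples satisfying the three matrix analog of Gerstenhaber's theorem}, J. Algebra \textbf{516} (2018), 245--270.

\bibitem{Sch}
M.~Schaps, \emph{Deformations of Cohen--Macaulay schemes of codimension 2 and non-singular deformations of space curves}, Amer. J. Math. \textbf{99} (1977), 669--685.

\bibitem{Siv}
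K.~\v{S}ivic, \emph{On varieties of commuting triples III}, Linear Algebra Appl. \textbf{437} (2012), 393--460.

\bibitem{Wad}
A.~R. Wadsworth, \emph{The algebra generated by two commuting matrices}, Linear and Multilinear Algebra \textbf{27} (1990), 159--162.

\end{thebibliography}

\end{document}
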